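\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Ev}{{\mathcal E}}
\newcommand{\Od}{{\mathcal O}}
\newcommand{\Pa}{{\mathcal P}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bpi}{{\boldsymbol \pi}}

\begin{document}

\title{Phase coexistence for $3$-colorings of $\Z^d$ without cutsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Galvin, Kahn, Randall and Sorkin, and of Peled, that proper $3$-colorings of $\Z^d$ have several Gibbs measures of maximal entropy when $d$ is large. Specifically, if the odd boundary vertices of a box are given color $0$ and the rest of the box is colored uniformly, then any given even vertex has color $0$ with probability at most $d^{O(1)}4^{-d}$.

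The proof involves no cutsets, no coarse-graining and no Peierls argument. Its main step is a second moment estimate, obtained from reflection in a diagonal hyperplane, which says that an average over the neighbors of one vertex is close to the corresponding average over the whole lattice. A variant of this estimate gives phase coexistence for every $d\ge 3$.
\end{abstract}

\section{Introduction}

A \emph{$3$-coloring} of a graph $G$ assigns to each vertex one of the colors $0,1,2$, with adjacent vertices receiving different colors. The set of these is denoted ${\mathcal C}_3(G)$; its members are the ground states of the $3$-state antiferromagnetic Potts model. A probability measure on ${\mathcal C}_3(\Z^d)$ is a \emph{Gibbs measure} if, given the colors outside any finite set, all proper completions are equally likely. The model shows \emph{phase coexistence} if there is more than one such measure.

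Write $\Ev$ and $\Od$ for the sets of vertices of $\Z^d$ with even and odd coordinate sum. Let $\Lambda_n=\{-n,\dots,n\}^d$, and for a box $\Lambda$ let $\partial\Lambda$ be the set of its vertices that have a neighbor outside it. For $n\ge1$ let $\nu_n$ be the uniform measure on
$$
\{\chi\in{\mathcal C}_3(\Lambda_n):\chi\equiv 0\mbox{ on }\Od\cap\partial\Lambda_n\},
$$
and let $\mu^{(0,\Od)}$ be any subsequential limit of the $\nu_n$. This is a Gibbs measure. Koteck\'y conjectured around 1985 that in high dimension it remembers its boundary condition. The conjecture was proved by Galvin, Kahn, Randall and Sorkin \cite{GKRS} and independently by Peled \cite{Peled}. Our purpose is to give a simpler proof, of the following form of the result.

\begin{thm}\label{thm-main}
There is a constant $C$ such that for all sufficiently large $d$, all $n$, and all $v\in\Ev\cap\Lambda_n$ and $w\in\Od\cap\Lambda_n$,
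$$
\nu_n(\chi(v)=0)\le d^C4^{-d}
\qquad\mbox{and}\qquad
\nu_n(\chi(w)\ne0)\le d^C4^{-d}.
$$
The same bounds therefore hold for $\mu^{(0,\Od)}$.
\end{thm}

By symmetry, $v$ takes each of the colors $1,2$ with probability at least $1/2-d^C4^{-d}$. So Theorem \ref{thm-main} contains Theorem 1.1 of \cite{GKRS} and its finite version, Theorem 2.1, in both of which the error is $e^{-\Omega(d)}$.\footnote{Our boundary condition is that of the abstract and Theorem 2.1 of \cite{GKRS} (we use the numbering of the 2012 arXiv version). The introduction there describes it through a set $W_n$ of unconstrained vertices. For the two descriptions to agree, the vertices added to $\Lambda_n$ to form $W_n$ should be the even ones of $\Lambda_{n+1}$.} It is remarked in \cite{GKRS} that more work would give $2^{-2d(1-o(1))}$; here that rate comes at no extra cost. Permuting the colors and exchanging $\Ev$ with $\Od$ produces six distinct Gibbs measures $\mu^{(i,\Od)}$, $\mu^{(i,\Ev)}$.

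A measure on ${\mathcal C}_3(\Z^d)$ has \emph{maximal entropy} if the entropy of its marginal on $\Lambda_n$ is within $o(|\Lambda_n|)$ of the logarithm of the number of colorings of $\Lambda_n$ that extend to $\Z^d$. For completeness we also prove the companion statement \cite[Theorem 1.2]{GKRS}.

\begin{thm}\label{thm-ent}
The measure $\mu^{(0,\Od)}$ has maximal entropy.
\end{thm}

The method is not confined to large $d$. One more page gives the following, which to our knowledge is new.

\begin{thm}\label{thm-three}
For every $d\ge3$ the measures $\nu_n$ converge, and $\mu^{(0,\Od)}$, $\mu^{(1,\Od)}$ and $\mu^{(2,\Od)}$ are distinct.
\end{thm}

The earlier proofs of phase coexistence that we know of are all Peierls arguments. This includes the extensions to positive temperature by Feldheim and Spinka \cite{FS} and to more colors by Peled and Spinka \cite{PS}. Their common difficulty is that there are too many cutsets for a union bound, so the cutsets must be grouped by an intricate approximation scheme descended from Sapozhenko \cite{Sap} and Galvin and Kahn \cite{GK}. In \cite{GKRS} this scheme, and the flow estimate that goes with it, are imported from \cite{GK}. For the hard-core model, Hadas and Peled \cite{HP} recently found another route. They prove long-range order on a torus of fixed side by entropy methods, and transfer it to $\Z^d$ by the chessboard estimate and a Peierls argument.

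Like \cite{HP} we combine entropy with reflection positivity, but we apply the latter only to a two-point function and never estimate the probability of an interface. Our main lemma resembles the mean-field bound of Biskup and Chayes \cite{BC}. Theirs rests on the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, and so on Gaussian domination, which is not available for colorings. That reflections in coordinate and diagonal hyperplanes constrain the Fourier transform of a two-point function is an idea we take from Aizenman and Duminil-Copin \cite[Section 5]{ADC}. The point here is that a diagonal reflection is enough, by itself, for the mean-field bound. The monotonicity we use is due to Benjamini, H\"aggstr\"om and Mossel \cite{BHM} (see also \cite{CPST} for the resulting infinite-volume limit), and the closing entropy estimate is in the manner of Kahn \cite{Kahn}.

Like \cite{Peled} we work with height functions, so the argument is particular to three colors. We do not treat the torpid mixing results of \cite{GKRS}.

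\medskip

Section \ref{sec-main} proves Theorem \ref{thm-main}, assuming Lemma \ref{lem-main}, and Section \ref{sec-lemma} proves that lemma. These two sections do not depend on Sections \ref{sec-ent} and \ref{sec-three}, which prove Theorems \ref{thm-ent} and \ref{thm-three}.

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

\subsection{Notation and tools}

Throughout, $d\ge3$. We write $e_1,\dots,e_d$ for the standard basis, $N(x)$ for the set of neighbors of $x$, $N(D)$ for $\bigcup_{x\in D}N(x)$, and $\chi_B$ for the restriction of $\chi$ to $B$. Logarithms are to base $2$, and $H$ denotes both Shannon entropy and the binary entropy function.

Besides the ergodic theorem and basic facts on Fourier series, we use three classical inequalities. In the first two, $L$ is a finite distributive lattice.
\begin{itemize}
\item \emph{Four functions theorem} \cite{AD}. If $w_1,\dots,w_4:L\to[0,\infty)$ satisfy $w_1(h)w_2(g)\le w_3(h\wedge g)w_4(h\vee g)$ for all $h,g$, then $\sum w_1\sum w_2\le\sum w_3\sum w_4$.
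\item \emph{FKG inequality} \cite{FKG}. If a probability measure $w$ on $L$ satisfies $w(h)w(g)\le w(h\wedge g)w(h\vee g)$ for all $h,g$, then increasing functions are nonnegatively correlated under $w$.
\item \emph{Shearer's lemma} \cite{CGFS}. If $\chi$ is a random function on a finite set $D$, and each point of $D$ lies in at least $k$ of the sets $B_j\subseteq D$, then $kH(\chi)\le\sum_jH(\chi_{B_j})$.
\end{itemize}

\subsection{Restating Theorem \ref{thm-main} for height functions}\label{sec-heights}

A \emph{height function}, on a box or on $\Z^d$, is an integer-valued function $h$ that is even on $\Ev$ and changes by exactly $1$ across each edge. Let $D\subset\Ev$ be finite and let $0<\lambda\le1$. On a box $\Lambda\supseteq D\cup N(D)$, choose a height function with probability proportional to
\begin{equation}\label{weight}
w(h)=\lambda^{\sum_{x\in\Lambda}|h(x)|}\,\one\{h\equiv0\mbox{ on }(\Ev\cap\Lambda)\setminus D\}.
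\end{equation}
Enlarging $\Lambda$ only adds zeros at even vertices and independent fair signs at odd ones. So these laws are the marginals of a single measure $\mu_D=\mu_{D,\lambda}$ on height functions on $\Z^d$.

\begin{thm}\label{thm-height}
There is a constant $C$ such that for all sufficiently large $d$, all finite $D\subset\Ev$ and all $x\in\Ev$,
$$
\mu_{D,1}(h(x)\ne0)\le d^C4^{-d}.
$$
\end{thm}

The base $4$ is best possible, since for $D=\{x\}$ the probability is $2/(4^d+2)$.

To deduce Theorem \ref{thm-main}, translate by $e_1$, so that the box is $\Lambda=\Lambda_n+e_1$ and color $0$ is imposed on $\Ev\cap\partial\Lambda$. Given such a coloring $\chi$, assign to each directed edge $xy$ the number $\pm1$ that is congruent to $\chi(y)-\chi(x)$ modulo $3$. The sum around a unit square is divisible by $6$ and has absolute value at most $4$, so it vanishes. The numbers are therefore the increments of a unique height function $h$ vanishing at a chosen vertex of $\Ev\cap\partial\Lambda$, and $\chi=h\bmod3$. Two vertices with the same color and a common neighbor have the same height, and $\partial\Lambda$ is connected, so $h$ vanishes on all of $\Ev\cap\partial\Lambda$.

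Thus the translate of $\nu_n$ is the law of $h\bmod 3$ on $\Lambda$ under $\mu_{D,1}$, where $D=\Ev\cap(\Lambda\setminus\partial\Lambda)$. If $h(x)=0$, then $x$ has color $0$ and its neighbors do not. So Theorem \ref{thm-height} gives both bounds of Theorem \ref{thm-main}.

\subsection{Preview}

We prove the bound for each $\lambda<1$, uniformly in $\lambda$. The probability that $h(x)\ne0$ increases with $D$, so it suffices to bound its value $\eps$ in the infinite-volume limit, where we have all the symmetries that preserve $\Ev$.

The main lemma says that the neighborhood of a typical vertex is a fair sample of the opposite parity class. A vertex of height at least $2$ has no negative neighbor, so heights $\ge2$ and heights $\le-1$ cannot both be common. The factor $\lambda$ centers the surface, making the former no more common than the latter. Hence $\eps=o(1)$.

A second use of the main lemma shows that the even vertices of nonzero height are spread out: a neighborhood that contains one typically contains only $o(d)$. Such a neighborhood gains little entropy from them, while the vertex at its center loses a whole bit. Shearer's lemma turns this imbalance into the exponential bound.

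\subsection{The infinite-volume measure}

\begin{lemma}\label{lem-mono}
If $D\subseteq D'$ and $F$ is an increasing function of $|h|$, then $\mu_D(F)\le\mu_{D'}(F)$.
\end{lemma}

\begin{proof}
Work in a large box. A height function is specified by the nonnegative height function $|h|$ together with an arbitrary sign on each component of $\{h\ne0\}$. So $\mu_{D'}$ gives $|h|$ probability proportional to $2^{k(A)}w(|h|)$, where $A=\{x\in\Ev:h(x)\ne0\}$ and $k(A)$ is the number of components of $\Od\cup A$ in the box.

Adding $x$ to $A$ lowers $k$ by one less than the number of components meeting $N(x)$, and this number can only fall as $A$ grows. Hence $k(A\cup A')+k(A\cap A')\ge k(A)+k(A')$, and the FKG inequality applies to $|h|$. Finally, $\mu_D$ is $\mu_{D'}$ conditioned on the decreasing event that $|h|\equiv0$ on $D'\setminus D$.
\end{proof}

For even $k\ge0$ we have
\begin{equation}\label{tail}
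\mu_D(h(0)=k+2)\le\lambda^2\mu_D(h(0)=k).
\end{equation}
Indeed, if $h(0)=k+2$, replace $h$ by $2k+2-h$ on the component of $\{h\ne k+1\}$ containing $0$. This map is injective, respects the boundary condition, and lowers $|h|$ by at least $2$ wherever it acts. So the hypothesis of the next lemma holds whenever $\lambda<1$.

Let $\I$ be the $\sigma$-algebra of events invariant under translation by all vectors of $\Ev$. For an invariant measure, the ergodic theorem identifies conditional expectations given $\I$ with limits of averages over the translates by $\Ev\cap\Lambda_n$.

\begin{lemma}\label{lem-limit}
Fix $\lambda$, and suppose that the laws of $h(0)$ under the $\mu_D$ are tight. Then, as $D$ increases to $\Ev$ in any manner, $\mu_D$ converges to a measure $\mu$ with the following properties.
\begin{enumerate}
\item[(a)] It is invariant under $h\mapsto-h$ and under the automorphisms of $\Z^d$ that preserve $\Ev$.
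\item[(b)] For each $k$, $\mu(|h(0)|\le k\mid\I)$ is almost surely constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The indicator that $h$ takes given values on a finite set is a linear combination of products
$$
\prod_{x\in A}{\rm sgn}\,h(x)\prod_{x\in B}\one\{|h(x)|\ge k_x\},
\qquad A\subseteq B\mbox{ finite},\quad k_x\ge1.
$$
Given $|h|$, the expectation of such a product is the indicator that $|h(x)|\ge k_x$ on $B$ and that every component of $\{h\ne0\}$ contains an even number of points of $A$. This is increasing in $|h|$, so by Lemma \ref{lem-mono} its mean converges to its supremum over $D$. With tightness this gives $\mu$. The limit does not depend on how $D$ grows, and (a) follows.

For (b), let $\xi_x=\one\{|h(x)|\le k\}$ and $\bar\xi=\mu(\xi_0\mid\I)$. Fix $D$. If $x,y\in\Ev$ are far enough apart, then $\xi_x$ and $\xi_y$ are independent under $\mu_{(D+x)\cup(D+y)}$, so Lemma \ref{lem-mono} gives $\mu(\xi_x\xi_y)\le\mu_D(\xi_0)^2$. Averaging over $x,y$ and then letting $D$ grow, we get $\mu(\bar\xi^{\,2})\le\mu(\bar\xi)^2$.
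\end{proof}

From now on $\E$ denotes expectation under $\mu$. The next lemma is the centering promised in the preview. It is the only trace here of the shift map of \cite{GK,GKRS}.

\begin{lemma}\label{lem-center}
Let $\lambda<1$, and set $\alpha=\mu(h(0)\ge2\mid\I)$ and $\beta=\mu(h(e_1)\le-1\mid\I)$. Then $\alpha\le\beta$ almost surely.
\end{lemma}

\begin{proof}
Fix $\tau>0$. For finite $B\subset\Z^d$ let $\A(B)$ be the event that $h\ge1$ on at least $(1/2+\tau)|B|$ vertices of $B$. We show that
\begin{equation}\label{four}
\mu_D(\A(B))\,\mu_D(\A(B+e_1))\le\lambda^{4\tau|B|}.
\end{equation}
On a large box $\Lambda$, the law of $h$ is proportional to the weight $w$ of \eqref{weight}, and the law of the height function $x\mapsto1-h(x+e_1)$ is proportional to
$$
w'(g)=\lambda^{\sum_{x\in\Lambda}|g(x)-1|}\,\one\{g\equiv1\mbox{ on }(\Od\cap\Lambda)\setminus(D-e_1)\}.
$$
Take any height functions $h,g$ on $\Lambda$ with $w(h)w'(g)>0$. Their pointwise minimum $h\wedge g$ and maximum $h\vee g$ are again height functions. If $x\in\Ev\setminus D$, then $g=1$ at a neighbor of $x$ (at $x-e_1$, or at any neighbor if $x\in\partial\Lambda$), so $(h\wedge g)(x)=0$. In the same way $h\vee g\equiv1$ on $\Od\setminus(D-e_1)$. Moreover, at each vertex,
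$$
|h|+|g-1|=|h\wedge g|+|(h\vee g)-1|+2\cdot\one\{h\ge1,\ g\le0\}.
$$
If each of $h\ge1$ and $g\le0$ holds on at least $(1/2+\tau)|B|$ vertices of $B$, then both hold on at least $2\tau|B|$ vertices, and so
$$
w(h)w'(g)\le\lambda^{4\tau|B|}w(h\wedge g)w'(h\vee g).
$$
The four functions theorem now gives \eqref{four}.

Let $D$ increase to $\Ev$, and then take $B=\Lambda_n$ with $n\to\infty$. In both $B$ and $B+e_1$ the proportion of vertices with $h\ge1$ tends almost surely to $(\alpha+1-\beta)/2$. Hence $\mu(\alpha-\beta>2\tau)^2=0$.
\end{proof}

\subsection{The main lemma}

\begin{lemma}\label{lem-main}
Let $\lambda<1$, let $\Pa$ be $\Ev$ or $\Od$, and let $f:\Z\to\R$ be bounded. For $x\in\Pa$ set $\xi_x=f(h(x))$ and $\bar\xi=\E(\xi_x\mid\I)$. If $y\notin\Pa$ and $K=\frac1{2d}\sum_{x\in N(y)}\xi_x$, then
$$
\E(K-\bar\xi)^2=\E K^2-\E\bar\xi^{\,2}\le\frac{50}{d}\,\E\xi_x^2 .
$$
\end{lemma}

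The equality holds because $\bar\xi=\E(K\mid\I)$. The inequality is proved in Section \ref{sec-lemma}.

\subsection{Proof of Theorem \ref{thm-height}}

Fix $\lambda<1$ and set $\eps=\mu(h(0)\ne0)>0$. We show that $\eps\le d^{O(1)}4^{-d}$, with all estimates uniform in $\lambda$. This is enough, since $\mu_{D,\lambda}(h(x)\ne0)\le\eps$ by Lemma \ref{lem-mono}, and for fixed $D$ we may let $\lambda\to1$.

\medskip\noindent\emph{Nonzero heights are rare.}
Apply Lemma \ref{lem-main} with $\Pa=\Od$, $y=0$ and $\xi_x=\one\{h(x)\le-1\}$, so that $\bar\xi=\beta$. If $h(0)\ge2$ then $K=0$. By sign symmetry, Jensen's inequality and Lemma \ref{lem-center},
\begin{equation}\label{rare}
(\eps/2)^3=(\E\alpha)^3\le\E(\alpha\beta^2)
=\E\big(\one\{h(0)\ge2\}\beta^2\big)\le\E(K-\beta)^2\le\frac{50}d .
\end{equation}

\medskip\noindent\emph{Nonzero heights are spread out.}
Now apply Lemma \ref{lem-main} with $\Pa=\Ev$, $y\in\Od$ and $\xi_x=\one\{h(x)\ne0\}$. Here $\bar\xi=\eps$ by Lemma \ref{lem-limit}(b). Let $\delta=\mu(K>0)$ be the probability that $h$ is not identically zero on $N(y)$. By Cauchy--Schwarz,
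$\eps^2=(\E K)^2\le\delta\,\E K^2\le\delta(\eps^2+50\eps/d)$. That is,
\begin{equation}\label{spread}
\eps\le\eta\delta,\qquad\mbox{where }\eta=\eps+50/d .
\end{equation}
By \eqref{rare}, $\eta=o(1)$ as $d\to\infty$; in particular we may assume $\eta\le1/2$.

\medskip\noindent\emph{Entropy.}
Let $\chi=h\bmod3$. We claim that under $\mu$,
\begin{equation}\label{shearer}
1\le\frac1{2d}H(\chi_{N(y)})+H(\chi(y)\mid\chi_{N(y)}).
\end{equation}
Consider first $\mu_D$ with $D=\Ev\cap\Lambda_n$. On $D\cup N(D)$ the coloring determines $h$, and the $2^{|N(D)|}$ configurations that vanish on $D$ all have the largest possible weight. So no configuration there has probability above $2^{-|N(D)|}$. The chain rule and Shearer's lemma give
$$
|N(D)|\le H(\chi_D)+H(\chi_{N(D)}\mid\chi_D)
\le\sum_{y\in N(D)}\Big(\frac1{2d}H(\chi_{N(y)})+H(\chi(y)\mid\chi_{N(y)})\Big).
$$
The summands are bounded, and by Lemma \ref{lem-limit} they tend to the right side of \eqref{shearer} as the distance from $y$ to $\partial\Lambda_n$ grows. Dividing by $|N(D)|$ and letting $n\to\infty$ proves \eqref{shearer}.

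Given $K=0$, the coloring vanishes on $N(y)$. Given $K>0$, each vertex of $N(y)$ has a nonzero color with probability at most $\eps/\delta\le\eta$. Hence
$$
H(\chi_{N(y)})\le H(\delta)+2d\,\delta\,(H(\eta)+\eta).
$$
Next, $\chi(y)$ is determined by $\chi_{N(y)}$ unless $h$ is constant on $N(y)$, in which case it has two possible values. The constant is $0$ with probability $1-\delta$ and is nonzero with probability at most $\eps$, so
$$
H(\chi(y)\mid\chi_{N(y)})\le1-\delta+\eta\delta .
$$
Inserting these two bounds in \eqref{shearer} and using $H(\delta)\le\delta\log(e/\delta)$, we obtain
\begin{equation}\label{final}
\eps\le\delta\le e\cdot2^{-2d(1-H(\eta)-2\eta)}.
\end{equation}
Since $\eta=o(1)$, this shows that $\eps$ is exponentially small. But then $\eta=O(1/d)$, and \eqref{final} gives $\eps\le d^{O(1)}4^{-d}$. \qed

\section{Proof of Lemma \ref{lem-main}}\label{sec-lemma}

\subsection{Reflection positivity}\label{sec-rp}

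In this subsection $f$ need not be bounded, provided $\E\xi_x^2<\infty$. Put $G(z)=\E\xi_x\xi_{x+z}$ for $z\in\Ev$, where $x\in\Pa$ is arbitrary, and put $G(z)=0$ for $z\in\Od$. The kernel $G(x-x')$ is a covariance on each parity class and vanishes between them, so it is positive semidefinite. Hence
$$
G(z)=\int e^{iz\cdot p}\,dS(p)
$$
for a positive measure $S$ on $\T^d=(\R/2\pi\Z)^d$, of total mass $\E\xi_x^2$. By Lemma \ref{lem-limit}(a), $S$ is invariant under permutations and sign changes of the coordinates. Since $G$ vanishes on $\Od$, it is also invariant under translation by $\bpi=(\pi,\dots,\pi)$.

Write $\phi(p)=\frac1d\sum_j\cos p_j$. Then $\E K^2=\int\phi^2\,dS$. Averaging $\xi$ over $\Pa\cap\Lambda_n$ and letting $n\to\infty$ gives $\E\bar\xi^{\,2}=S(\{0,\bpi\})$. So Lemma \ref{lem-main} is the statement that
\begin{equation}\label{goal}
\int_{p\ne0,\bpi}\phi^2\,dS\le\frac{50}d\,S(\T^d).
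\end{equation}

Let $v$ be one of the vectors $e_j\pm e_k$ ($j\ne k$) or $2e_j$, and let $\theta$ be the reflection in the hyperplane $v^\perp$. (For \eqref{goal} we need only $v=e_1-e_2$.) Call a continuous function $Q:\T^d\to{\mathbb C}$ \emph{$v$-analytic} if, for every $p$, the Fourier series of $\tau\mapsto Q(p+\tau v)$ has no negative frequencies. The following is reflection positivity through sites \cite{FILS}, written in terms of $S$.

\begin{claim}\label{claim-rp}
If $Q$ is $v$-analytic, then $\int Q(p)\overline{Q(\theta p)}\,dS(p)\ge0$.
\end{claim}

\begin{proof}
The Fourier coefficients of $Q$ vanish outside the half-space $\{x\cdot v\ge0\}$. By Fej\'er's theorem we may assume that $Q=\sum q_xe^{ix\cdot p}$ is a finite sum over this half-space. The integral is then $\sum q_x\overline{q_{x'}}\,G(x-\theta x')$, and only pairs $x,x'$ of equal parity contribute. The terms with $x,x'\in\Pa$ add up to $\E F\overline{F'}$, where
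$$
F=\sum_{x\in\Pa}q_x\xi_x,\qquad F'=\sum_{x\in\Pa}q_x\xi_{\theta x}.
$$
No edge of $\Z^d$ has its ends strictly on opposite sides of $v^\perp$. So if $\theta D=D$, then under $\mu_D$, given $h$ on $v^\perp$, the variables $F$ and $F'$ are independent and have the same law. Hence $\mu_D(F\overline{F'})\ge0$. Letting $D$ grow gives $\E F\overline{F'}\ge0$ for bounded $f$, and truncation gives it in general.

The terms with $x,x'\notin\Pa$ are reduced to the case just treated by translating $x$ and $x'$ by a basis vector orthogonal to $v$.
\end{proof}

\subsection{The test function}

We prove \eqref{goal} by applying Claim \ref{claim-rp} once. Write
$$
c_j=\cos p_j,\qquad u_j=1-c_j,\qquad U=\sum_{j\ge1}u_j=d(1-\phi),\qquad R=\sum_{j\ge3}u_j,\qquad a=1-\frac Rd .
$$
Take $v=e_1-e_2$ and put $p_1=s+t$, $p_2=s-t$. Moving in the direction $v$ changes only $t$, the reflection is $t\mapsto-t$, and $U=R+2-2\cos s\cos t$. The test function will have $U$ in its denominator, which lets it detect mass of $S$ arbitrarily close to $p=0$.

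For real $A,B,b$ with $A>|B|$, the function
\begin{equation}\label{analytic}
\frac{\cos t-b+i\kappa\sin t}{A-B\cos t},\qquad\mbox{where }\kappa=\frac{A-bB}{\sqrt{A^2-B^2}},
\end{equation}
has no negative frequencies in $t$. This is clear if $B=0$. Otherwise \eqref{analytic} is a rational function of $e^{it}$ that is bounded near $0$. Its denominator has just one zero in the closed unit disc, a simple one, at which $\cos t=A/B$ and $i\sin t=-\sqrt{A^2-B^2}/B$. The numerator vanishes there too.

Use this with $A=R+2$, $B=2\cos s$ and $b=a\cos s$. Set $M=R+2\sin^2s$. Where $M>0$ we have
$$
0<A^2-B^2=R^2+4R+4\sin^2s\le(R+4)M
\qquad\mbox{and}\qquad A-bB\ge M,
$$
the last because $a\le1$. So $(R+4)\kappa^2\ge M$. For $m\ge1$ define
$$
Q=\omega_m(M)\,e^{is}\sqrt{R+4}\;\frac{\cos t-a\cos s+i\kappa\sin t}{U},
$$
where the $\omega_m:[0,\infty)\to[0,1]$ are continuous, vanish near $0$, and increase to $1$ on $(0,\infty)$. The factor $e^{is}$ makes $Q$ periodic in $p_1$ and $p_2$, so $Q$ is $v$-analytic. Taking real parts in Claim \ref{claim-rp} gives
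$$
\int\omega_m(M)^2\,\frac{R+4}{U^2}\Big((\cos t-a\cos s)^2-\kappa^2\sin^2t\Big)\,dS\ge0 .
$$
Using $(R+4)\kappa^2\ge M$ and monotone convergence, we conclude that
\begin{equation}\label{rp1}
\int_{p\ne0}\frac{(R+2\sin^2s)\sin^2t}{U^2}\,dS
\le\int_{p\ne0}\frac{(R+4)(\cos t-a\cos s)^2}{U^2}\,dS .
\end{equation}

\subsection{Symmetrizing}

The symmetry $p_2\mapsto-p_2$ shows that \eqref{rp1} also holds with $s$ and $t$ exchanged. We add the two inequalities. From
$$
\cos^2s+\cos^2t=1+c_1c_2,\qquad 2\sin s\sin t=u_1-u_2,\qquad(\cos t-\cos s)^2=u_1u_2
$$
we get
\begin{align*}
(R+2\sin^2s)\sin^2t+(R+2\sin^2t)\sin^2s&=U(u_1+u_2)-(R+4)u_1u_2,\\
(\cos t-a\cos s)^2+(\cos s-a\cos t)^2&=2a\,u_1u_2+(1-a)^2(1+c_1c_2).
\end{align*}
Each term on the right is bounded after division by $U^2$, so we may rearrange to obtain
\begin{equation}\label{rp2}
\int_{p\ne0}\frac{u_1+u_2}U\,dS
\le\int_{p\ne0}\frac{R+4}{U^2}\Big[(1+2a)u_1u_2+(1-a)^2(1+c_1c_2)\Big]\,dS .
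\end{equation}
The bracket is $u_1u_2$ plus two squares, so it is nonnegative and we may replace the factor $R+4$ by $U+4$. Since $\phi\le a\le\min\{1,\phi+4/d\}$, the bracket is at most
\begin{equation}\label{bracket}
(1+2\phi+8/d)\,u_1u_2+(1-\phi)^2(1+c_1c_2).
\end{equation}

Now average over permutations of the coordinates. The left side of \eqref{rp2} becomes $\frac2dS(p\ne0)$. Over pairs $j\ne k$, the average of $c_jc_k$ is $\phi^2-V$ and the average of $u_ju_k$ is $(1-\phi)^2-V$, where $V=\sum_j(c_j-\phi)^2/(d(d-1))\ge0$. In the average of \eqref{bracket} the coefficient of $-V$ is $2+\phi^2+8/d>0$, so that average is at most $(1-\phi)^2(2+2\phi+\phi^2+8/d)$. Multiplying by $d$ and recalling that $U=d(1-\phi)$, we find
\begin{align*}
2S(p\ne0)&\le\int_{p\ne0}\Big(1-\phi+\frac4d\Big)\Big(2+2\phi+\phi^2+\frac8d\Big)\,dS\\
&\le\int_{p\ne0}\Big(2-\phi^2-\phi^3+\frac{50}d\Big)\,dS .
\end{align*}
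So $\int_{p\ne0}(\phi^2+\phi^3)\,dS\le\frac{50}dS(\T^d)$. The integrand vanishes at $\bpi$. The integral of $\phi^3$ over $\{p\ne0,\bpi\}$ is zero, because translation by $\bpi$ preserves $S$ and changes the sign of $\phi$. This proves \eqref{goal}, and completes the proof of Theorem \ref{thm-main}. \qed

\section{Proof of Theorem \ref{thm-ent} (maximal entropy)}\label{sec-ent}

This is a condensed form of the argument in \cite[Section 5]{GKRS}. Consider the colorings of a finite subgraph of $\Z^d$ that vanish on a given subset of $\Od$, and let $x$ be another odd vertex. At least a third of these colorings also vanish at $x$. Indeed, if $\chi(x)=i\ne0$, exchange $0$ and $i$ on the component of $\chi^{-1}(\{0,i\})$ containing $x$. This is injective for each $i$, and it changes no odd vertex of color $0$.

Let $m>n+1$, and let $Z$ be the number of colorings of $\Lambda_m\setminus\Lambda_n$ that vanish on $\Od\cap\partial\Lambda_m$. By the last paragraph, at least $3^{-|\partial\Lambda_{n+1}|}Z$ of them vanish on $\Od\cap\partial\Lambda_{n+1}$. Likewise, at least $3^{-|\partial\Lambda_n|}|{\mathcal C}_3(\Lambda_n)|$ colorings of $\Lambda_n$ vanish on $\Od\cap\partial\Lambda_n$.

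Any two such colorings fit together. On an edge between the two layers the odd end has color $0$, while the even end does not, because it has an odd neighbor in its own layer. On the other hand, a coloring of $\Lambda_n$ has at most $Z$ extensions in the support of $\nu_m$. Its probability under $\nu_m$, and so under $\mu^{(0,\Od)}$, is therefore at most
$$
3^{|\partial\Lambda_n|+|\partial\Lambda_{n+1}|}\big/|{\mathcal C}_3(\Lambda_n)| .
$$
Hence $H(\chi_{\Lambda_n})\ge\log|{\mathcal C}_3(\Lambda_n)|-o(|\Lambda_n|)$. \qed

\section{Proof of Theorem \ref{thm-three} (all $d\ge3$)}\label{sec-three}

A different choice of test functions in Claim \ref{claim-rp} shows that the height function is localized in every dimension $d\ge3$. (For $d=2$ it is not \cite{CPST}.)

\begin{lemma}\label{lem-var}
There is a constant $C$ such that $\mu_{D,1}(h(0)^2)\le C$ for all $d\ge3$ and all finite $D\subset\Ev$.
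\end{lemma}

\begin{proof}
As before it is enough to bound $\E h(0)^2$ uniformly over $\lambda<1$. This moment is finite by \eqref{tail}, so Section \ref{sec-rp} applies with $\Pa=\Ev$ and $\xi_x=h(x)$.

All functions below depend only on the first three coordinates, and we now write $p=(p_1,p_2,p_3)$. Let $\Gamma=\{0,(\pi,\pi,\pi)\}+2\pi\Z^3$. Let ${\mathcal J}$ be the $\sigma$-algebra of events invariant under the even translations of the first three coordinates, and put $\bar h=\E(h(0)\mid{\mathcal J})$. Averaging over three-dimensional boxes gives
$$
\E(h(0)-\bar h)^2=S(p\notin\Gamma).
$$

Let $v$ be one of the six vectors $e_j\pm e_k$ ($j<k\le3$) or the three vectors $2e_j$ ($j\le3$). Set
$$
\rho=\frac{|v|}2\,{\rm dist}(p,\Gamma+\R v),\qquad r=\frac{1-\rho}{1+\rho},\qquad
Q_v=\frac{e^{iv\cdot p}-r}{1-re^{iv\cdot p}},
$$
with $Q_v=-1$ where $\rho=0$. Then $|Q_v|=1$, $Q_v$ is $\Gamma$-periodic, and $\overline{Q_v(\theta p)}=Q_v(p)$. Since $\rho$ is constant in the direction $v$, and $|r|<1$ where $\rho>0$, the function $\omega_m(\rho)Q_v$ is $v$-analytic. Apply Claim \ref{claim-rp} and let $m\to\infty$. Since $Q_v^2=1$ where $\rho=0$, we get
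\begin{equation}\label{rp3}
\int_{p\notin\Gamma}{\rm Re}\,Q_v^2\,dS\ge0 .
\end{equation}

For small $p\ne0$ we have $Q_v=(\rho+iT)/(\rho-iT)$, with $T=\tan(v\cdot p/2)$ and $\rho=\frac{|v|}2{\rm dist}(p,\R v)$. So as $p\to0$,
$$
{\rm Re}\,Q_v^2=1-8y_v+8y_v^2+o(1),\qquad\mbox{where }y_v=\frac{(v\cdot p)^2}{|v|^2|p|^2}.
$$
Give weight $2$ to each of the six diagonal vectors and weight $1$ to each of the other three. The weighted sums of $1$, $y_v$ and $y_v^2$ are $15$, $5$ and $3$, whatever the direction of $p$. For the last of these, if $|p|=1$ the sum is
$$
\sum_{j<k}(p_j^4+6p_j^2p_k^2+p_k^4)+\sum_jp_j^4=3 .
$$
The weighted sum $\Psi$ of the ${\rm Re}\,Q_v^2$ therefore tends to $15-40+24=-1$ as $p$ approaches $\Gamma$.

Also $\Psi\le15$ everywhere, and $\psi=1-\frac19(c_1+c_2+c_3)^2$ is positive off $\Gamma$. So for some absolute constant $C_0$ we have $\Psi\le-\frac12+C_0\psi$ off $\Gamma$. Now $\int\psi\,dS$ is an average of terms $\frac12\E(h(z)-h(0))^2$ with $z$ at most two steps from $0$, so it is at most $2$. Thus \eqref{rp3} gives
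$$
\E(h(0)-\bar h)^2=S(p\notin\Gamma)\le4C_0 .
$$

It remains to bound $\bar h$. Taking three-dimensional boxes for $B$ in \eqref{four} shows that Lemma \ref{lem-center} holds with ${\mathcal J}$ in place of $\I$. The events $h(0)\ge2$ and $h(e_1)\le-1$ are disjoint, so $\mu(h(0)>0\mid{\mathcal J})\le1/2$. By sign symmetry, $0$ is then a median of $h(0)$ given ${\mathcal J}$. A mean is within one standard deviation of any median, so $\E\bar h^2\le4C_0$ and $\E h(0)^2\le8C_0$.
\end{proof}

By Lemma \ref{lem-var}, Lemma \ref{lem-limit} applies with $\lambda=1$. By Section \ref{sec-heights} the $\nu_n$ then converge, and $\mu^{(0,\Od)}$ is a translate of the law of $\chi=h\bmod3$ under $\mu$. By Lemma \ref{lem-limit}(b) and the ergodic theorem, the average of $h^2$ over $\Ev\cap\Lambda_n$ tends almost surely to a finite constant $\sigma^2$.

A \emph{lift} of a coloring is an integer function, congruent to it modulo $3$, that changes by exactly $1$ across each edge. Any two lifts differ by a constant. Let $\A$ be the set of colorings having a lift whose mean square over $\Ev\cap\Lambda_n$ tends to $\sigma^2$. Then $\chi\in\A$ almost surely.

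Suppose that two of the three measures in Theorem \ref{thm-three} coincide. Then the law of $\chi$ is invariant under cyclic permutation of the colors, so $\chi$, $\chi+1$ and $\chi+2$ all lie in $\A$ almost surely. This means that the quadratics
$$
k\longmapsto\frac1{|\Ev\cap\Lambda_n|}\sum_{x\in\Ev\cap\Lambda_n}(h(x)+k)^2
$$
tend to $\sigma^2$ at three distinct integers $k$. By Lagrange interpolation their leading coefficients tend to $0$. But they are monic, a contradiction. \qed

\end{document}
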